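\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\gv}{\mathbf g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[2]
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

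\title{On splash singularities for the free boundary Euler equations:\\ starting from a flat interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth, finite energy solutions of the two-dimensional free boundary Euler equations with gravity whose interface is initially a straight line, turns over, and touches itself at one point in finite time. The Rayleigh-Taylor condition holds strictly up to and including the time of contact. More generally, every analytic, asymptotically flat, stable datum can be made to splash in arbitrarily short time, near any given point of its interface. The domain is left unchanged, and the velocity is modified by a rotational field which is arbitrarily small in $C^\lambda\cap H^{1+\lambda}$, $\lambda<1/2$. The proofs perturb an explicit flow with zero pressure, and use vorticity placed far below the interface to fix the sign of the Rayleigh-Taylor function.
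\end{abstract}

\section{Introduction}

This paper is concerned with the formation of self-intersections in the free surface of a two-dimensional ideal fluid under gravity, the basic model for the trapping of air by a breaking wave. We say that the interface \emph{turns over} when it ceases to be a graph, and that it forms a \emph{splash} when it touches itself at one point while the curve and the velocity stay smooth. We ask which initial shapes can lead to a splash and, in particular, whether a flat surface can.

The fluid has unit density and fills an infinitely deep, asymptotically flat domain $\Omega(t)\subset\RR^2$, whose boundary moves with the fluid. The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{euler}
\pa_tu+u\cdot\nabla u=\gv-\nabla p,\quad \dv u=0\quad\text{in }\Omega(t),\qquad p=0\quad\text{on }\pa\Omega(t),
\end{equation}
where $\gv=(0,-g)$ and $g>0$. We require $u$ and $\nabla p-\gv$ to be square integrable, and we allow the flow to have vorticity. If $n$ is the outer unit normal, the Rayleigh-Taylor function is
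$$
RT=-\pa_np\quad\text{on }\pa\Omega(t).
$$
A solution is in the \emph{stable regime} if $RT$ has a positive lower bound.

The Cauchy problem in the stable regime is well understood. For irrotational flows, Wu \cite{Wu} proved that $RT$ is always positive and obtained local well-posedness. With vorticity the sign has to be assumed \cite{CL,CS07,Lindblad,ZZ}, and the problem is ill-posed when it is reversed \cite{Ebin}.

Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{ccfgl} showed that a graph can turn over. G\'omez-Serrano and Granero-Belinch\'on \cite{GG} showed that a wave may turn in finite depth and recoil in infinite depth, both for water waves and for the Muskat problem. Splash singularities were discovered by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash}, and Coutand and Shkoller \cite{CS14} constructed them in three dimensions and with vorticity. They persist with surface tension \cite{splashst} or viscosity \cite{CS19}, but not in the presence of a second fluid \cite{FIL}. For a different singularity of rotational flows, the collapse of a cavity, see \cite{LY}.

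The constructions in \cite{splash,CS14} solve the equations for a short time backwards from the splash. Hence the initial domain cannot be prescribed, and it is already close to touching itself. The problem of reaching a splash from a graph was raised in \cite{splash} and is stated, for irrotational flows, as \cite[Conjecture 1.1]{structural}, together with numerical evidence and a plan for a computer-assisted proof. There are also exact potential flows which trap a bubble (see \cite{ZZZK}, and \cite{LP} for related solutions). These have no gravity, their velocity is unbounded, and their Rayleigh-Taylor function vanishes identically.

Here we show that, once vorticity is allowed, a splash needs no preparation of the interface. First, we exhibit a solution which starts from the half-plane with a small Schwartz velocity, turns over and splashes, without ever leaving the stable regime. Second, we show that the same mechanism can be inserted in any analytic stable datum, at any point of its interface. It follows that the data which splash are dense among the stable graphs, in a topology stronger than that of the energy.

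Our passage to analytic data follows \cite{GG}, which builds on \cite{ccfgl}. There, turning is reduced to a strict sign condition for explicit, piecewise defined data. The sign survives convolution with the heat kernel, and an existence theorem for analytic data then provides the solution. It is also shown in \cite{GG} that vorticity lying below the interface, on a jump of the permeability, can decide that sign. Submerged vorticity plays a similar role here. However, a flat interface is far from a splash, so our sign conditions must hold on a whole time interval, and the existence time cannot be taken small.

We start from flows with zero pressure, in which every particle moves along a straight line. Such flows are classical (see \cite{Ovs}), and we observe that one of them takes the half-plane to a splash. It is degenerate, since it has no gravity, infinite energy and $RT\equiv0$. When a small gravity is added, its interaction with the vorticity contributes to $RT$ at the same order as gravity itself, with no evident sign. This is the main difficulty. We show that the sign would be right if gravity grew fast enough in time, and we imitate such a gravity by means of a distant vortical perturbation of a weak shear flow. This step uses the sheared waves of Kelvin and Orr \cite{Kelvin,Orr}, and a Runge-type approximation of the kind employed in control theory \cite{GH}. No computer assistance is needed.

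Section \ref{seceq} contains the Lagrangian equation, the pressureless flows and their linearization. The results are stated in Section \ref{secres} and proved in Section \ref{secproof}.

\textbf{Notation:} we write $(a,b)^\perp=(-b,a)$, $\nabla^\perp=(-\pa_2,\pa_1)$, $\jx=(1+|x|^2)^{1/2}$ and $\HH=\{x_2<0\}$. The space $C^m_b$ consists of the functions with $m$ bounded continuous derivatives. A real function $h$ on $\HH$ or $\RR$ belongs to $H^m_\rho$ (resp. $C^m_\rho$) if $s\mapsto h(\cdot+se_1)$ extends to a bounded holomorphic map from $\{|\mathrm{Im}\,s|<\rho\}$ to $H^m$ (resp. $C^m_b$). The norm is the supremum over $s$. By Cauchy's estimate, $\pa_1$ maps these spaces to those of radius $\rho'<\rho$ with norm at most $(\rho-\rho')^{-1}$. We write $h\in\cH$ (resp. $h\in\cC$) if $h\in H^m_\rho$ (resp. $C^m_\rho$) for one $\rho>0$ and all $m$. The classes $C^j_t\cH$ and $C^j_t\cC$ are defined in the same way.

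\section{The Lagrangian equation}\label{seceq}

We label the particles by $x\in\HH$ and denote their positions by $X(x,t)$. Let $F=\nabla X$ be the matrix with columns $\pa_1X$, $\pa_2X$, and let $q=p\circ X$. The interface is the curve $z(\al,t)=X((\al,0),t)$, and \eqref{euler} becomes
\begin{equation}\label{lag}
X_{tt}=\gv-F^{-T}\nabla q,\qquad \pa_t\det F=0,\qquad q|_{\pa\HH}=0.
\end{equation}
We have $RT=-|F^{-T}e_2|\,\pa_2q$. The matrices $F$ and $F^{-1}$ will always be bounded, so the stable regime corresponds to $\inf_{\pa\HH}(-\pa_2q)>0$.

System \eqref{lag} makes sense even if $X$ is not injective, and injectivity can be read off the interface. Indeed, suppose that $X-x$ is bounded, $\det F>0$ on $\overline\HH$ and $z$ is injective. Then $X$ is a proper local diffeomorphism. The number of preimages of a point is constant on each side of the curve, and it changes by one across the curve. Points which are high enough have no preimage, so these numbers are $0$ and $1$. Since $X$ is open on $\HH$, no interior point is mapped to the curve. Thus $X$ is injective on $\overline\HH$, and \eqref{lag} gives a solution of \eqref{euler}.

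For a $2\times2$ matrix let $B^\sharp=(\tr B)I-B$ be its adjugate. We will often use
\begin{equation}\label{piola}
\det(B+B')=\det B+\tr(B^\sharp B')+\det B',\qquad \tr\big((\nabla Z)^\sharp\nabla Y\big)=\dv\big((\nabla Z)^\sharp Y\big).
\end{equation}

We now describe the pressureless flows. A \emph{profile} is a pair $(k,f)$ of smooth functions on $\RR$, where $f$ is a Schwartz function and $k'$ is nonnegative and bounded. The half-lines $x_1=\al-k(\al)x_2$ foliate $\overline\HH$, which defines a smooth function $\al(x)$. We set
\begin{equation}\label{defU}
U(x)=\Big(\int_{\al(x)}^\infty kf',\ f(\al(x))\Big),\qquad
A=\nabla U=\frac{f'(\al)}{1-x_2k'(\al)}\begin{pmatrix}-k(\al)&-k(\al)^2\\1&k(\al)\end{pmatrix}.
\end{equation}
Since $\tr A=\det A=0$, the matrix $F=I+tA$ has determinant one and inverse $I-tA$. Therefore $X=x+tU$, $q=0$ solves \eqref{lag} with $\gv=0$ for all times.

Next take $\gv=-\delta e_2$ and look for a solution of the form $X=x+tU+\delta Y$, $q=\delta(Q-X_2)$. Put $V=Y_t$, $F=I+tA$ and $G=F^{-1}F^{-T}$. To first order in $\delta$ we find
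\begin{equation}\label{lin}
V_t+F^{-T}\nabla Q=\cR,\qquad \dv(G\nabla Q+2AV)=\dv J,\qquad Q|_{\pa\HH}=h,\qquad V|_{t=0}=v,
\end{equation}
with $\cR=0$, $J=0$, $h=tf$ and $\dv v=0$. The second equation is then the condition $\pa_t^2\dv(F^{-1}Y)=0$. General data $\cR,J,h$ will be needed in the proofs. The sign of $RT$ is given, to first order, by the sign of
\begin{equation}\label{defb}
b=\pa_2(x_2+tU_2-Q)\big|_{\pa\HH}=1+tkf'-\pa_2Q\big|_{\pa\HH}.
\end{equation}

\section{Statement of the results}\label{secres}

We first make precise the behaviour that we are looking for.

\begin{defi}\label{defsplash}
A solution of \eqref{lag} \textbf{splashes in the stable regime} at time $T$ if:
\begin{enumerate}
\item $X_t\in C^1([0,T];H^m(\HH))$ for every $m$.
\item $RT$ has a positive lower bound on $\RR\times[0,T]$.
\item $X(\cdot,t)$ is injective on $\overline\HH$ for $t<T$, and there is exactly one pair $\al<\beta$ such that $z(\al,T)=z(\beta,T)$.
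\end{enumerate}
\end{defi}

For the half-plane we have the following theorem.

\begin{teo}\label{thmflat}
Let $g>0$, $0<\lambda<1/2$ and $\ep>0$. There is a divergence free Schwartz field $u_0$ on $\overline\HH$, with $\|u_0\|_{C^\lambda}+\|u_0\|_{H^{1+\lambda}}<\ep$, and there are times $0<T_1<T_2<\ep$, such that \eqref{lag} has a solution with $X(x,0)=x$, $X_t(x,0)=u_0(x)$ which satisfies:
\begin{itemize}
\item[(a)] It turns over at time $T_1$: $\inf_\al\pa_\al z_1(\al,t)$ is positive for $t<T_1$ and negative for $T_1<t\le T_2$.
\item[(b)] It splashes in the stable regime at time $T_2$.
\end{itemize}
\end{teo}

Our second result deals with general interfaces, which need not be graphs.

\begin{defi}
A pair $(\Omega_0,u_0)$ is an \textbf{analytic stable datum} if:
\begin{enumerate}
\item $\Omega_0=X_0(\HH)$, where $X_0$ is bi-Lipschitz, $\det\nabla X_0>0$, $X_0-x\in\cC$ and $X_{0,2}(\cdot,0)\in\cH$.
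\item $\dv u_0=0$ and $u_0\circ X_0\in\cH$.
\item $\inf RT>0$, where $-\Delta p=\tr((\nabla u_0)^2)$, $p|_{\pa\Omega_0}=0$ and $\nabla p-\gv\in L^2$.
\end{enumerate}
\end{defi}

\begin{teo}\label{thmgen}
Let $(\Omega_0,u_0)$ be an analytic stable datum, $y_0\in\pa\Omega_0$, $0<\lambda<1/2$ and $\ep>0$. There is a smooth divergence free field $w$ on $\overline{\Omega_0}$, with $\|w\|_{C^\lambda}+\|w\|_{H^{1+\lambda}}<\ep$, such that the datum $(\Omega_0,u_0+w)$ has a solution which splashes in the stable regime at a time $T<\ep$. The point of contact is at distance less than $\ep$ from $y_0$.
\end{teo}

This has the following consequence for data which are only smooth.

\begin{coro}\label{cordense}
Consider the data $(\zeta,u)$ such that $\Omega_0=\{x_2<\zeta(x_1)\}$, $\dv u=0$, $\inf RT>0$, and $\zeta,u$ belong to all the Sobolev spaces $H^j$. Fix $m$, $0<\lambda<1/2$ and $\ep>0$. Measure $\zeta$ in $H^m(\RR)$ and $u(x_1,x_2+\zeta(x_1))$ in $C^\lambda\cap H^{1+\lambda}(\HH)$. Then the data which splash in the stable regime before time $\ep$ are dense.
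\end{coro}

\begin{rem}
The perturbation has amplitude of order $\ell^{1/2}$ and is concentrated at a small scale $\ell$. It is large in $C^1$, so there is no conflict with local well-posedness.
\end{rem}

\begin{rem}
Vorticity is essential to our method, since an irrotational incompressible field with $\det\nabla u=0$ is constant. Theorem \ref{thmflat} realizes the sequence graph, turning, splash of \cite[Conjecture 1.1]{structural}, from the simplest possible graph, for rotational flows. We make no claim about irrotational flows or about surface tension.
\end{rem}

\section{Proof of the Theorems}\label{secproof}

The idea is to reduce both theorems to strict inequalities for a pressureless flow and for its linearization, on the fixed time interval $[0,2]$. The inequalities which express the splash are checked in Subsection \ref{subsplash}. The inequality $b>0$ is obtained in Subsection \ref{subsign}. In Subsection \ref{subexist} we prove that an analytic approximate solution with small pressure gradient is close to an exact one on the whole interval. We put these facts together in Subsection \ref{subend}.

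\subsection{The pressureless case}\label{subsplash}

Let $f_0\le0$ be the even function supported in $[-1,1]$ such that
$$
f_0'(\al)=c\,\al\,e^{-1/(1-\al^2)},\qquad |\al|<1,
$$
with $c>0$ to be fixed. Let $k_0$ be smooth and nondecreasing, with
$$
k_0(\al)=\al-2\ \text{ if }\al\le1,\qquad k_0(\al)=0\ \text{ if }\al\ge3.
$$
We denote by $U^0$, $A^0$, $X^0=x+tU^0$ and $z^0$ the objects associated to this profile. The field $U^0$ is bounded and vanishes for $x_1\ge3$, and $X^0(\overline\HH,t)\subset\overline\HH$. On the support of $A^0$ we have $\al=(x_1-2x_2)/(1-x_2)\in[-1,1]$, so that
\begin{equation}\label{decayA}
|\nabla^jA^0|\le C_j\jx^{-1},\qquad j\ge0.
\end{equation}

Consider the even function $d(\al)=\frac1\al\int_0^\al sf_0'(s)\,ds$. It satisfies $(\al^2d')'=\al\,(\al f_0')'$. On $(0,1)$ the function $\al f_0'$ is strictly log-concave and tends to zero at both ends, so its derivative is first positive and then negative. Hence $\al^2d'$ first increases from $0$ and then decreases to $-\int_0^1sf_0'<0$, which is its value for all $\al\geq1$. It follows that $d$ has a unique maximum point $\al_*$ in $(0,\infty)$, that $\al_*<1$, and that $d''(\al_*)<0$. We fix $c$ so that $d(\al_*)=1$. Then also $\al_*f_0'(\al_*)=1$.

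\begin{lem}\label{lemsplash}
For every $K\ge1$ there is $\eta>0$ with the following property. If $z$ is a family of curves such that $\|\pa_\al(z-z^0)\|_{C^1([-K,K]\times[0,2])}\le\eta$, there is $T\in(0,2)$ such that $z(\cdot,t)|_{[-K,K]}$ is injective for $t<T$ and identifies exactly one pair of points for $t=T$. Moreover, $\pa_\al z_1(-\al_*,T)<0$.
\end{lem}

\begin{proof}
Time-dependent translations do not affect the statement, so we may assume that $z(0,t)=z^0(0,t)$. The linear map $(y_1,y_2)\mapsto(y_1-2y_2,y_2)$, followed by a translation, takes $z^0$ to
$$
\big(\al(1-t\,d(\al)),\ tf_0(\al)\big).
$$
Suppose that $0<t\le1$ and that two parameters $\al\ne\beta$ give the same point. Then $f_0(\al)=f_0(\beta)$, so either $\beta=-\al$ or $|\al|,|\beta|\ge1$. The second case is impossible, because on $|\al|\ge1$ the first component has derivative one and the sign of $\al$. In the first case $t\,d(\al)=1$, which forces $t=1$ and $|\al|=\al_*$.

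Since $\pa_\al z^0=(I+tA^0)e_1\neq0$, the continuous function $(z^0(\al,t)-z^0(\beta,t))/(\al-\beta)$ vanishes on $[-K,K]^2\times[0,1]$ only at $(\pm\al_*,\mp\al_*,1)$. Fix small neighbourhoods of $\pm\al_*$. By compactness, if $\sigma$ and $\eta$ are small, every self-intersection of $z|_{[-K,K]}$ with $t\le1+\sigma$ has one parameter in each of them. If $\eta$ is small in terms of $\sigma$, there is none with $t\le1-\sigma$.

As $f_0'(\pm\al_*)\ne0$, for $|t-1|\le\sigma$ these two arcs are graphs over the vertical axis. Let $\mathcal G(y,t)$ be the abscissa of the arc near $\al_*$ minus that of the arc near $-\al_*$, at height $y$. For $z^0$ we have $\mathcal G=2\al(1-t\,d(\al))$ with $y=tf_0(\al)$. Thus, at the point of contact,
$$
\mathcal G=\pa_y\mathcal G=0,\qquad \pa_y^2\mathcal G>0,\qquad \pa_t\mathcal G=-2\al_*<0.
$$
The two inequalities persist for $z$ in a fixed neighbourhood. So $\min_y\mathcal G$ is attained at a single point and is strictly decreasing in $t$. It is positive at $1-\sigma$ and negative at $1+\sigma$, and we let $T$ be its zero. The last claim follows from $\pa_\al z_1^0(-\al_*,1)=-2f_0'(\al_*)<0$.
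\end{proof}

\subsection{The sign of the Rayleigh-Taylor function}\label{subsign}

In this subsection we prove the following result.

\begin{prop}\label{propsign}
For every $\eta>0$ there are a profile $(k,f)$ and a divergence free field $v$ such that:
\begin{itemize}
\item[(a)] $\|\pa_1(U-U^0)(\cdot,0)\|_{C^1_b(\RR)}\le\eta$.
\item[(b)] $U$, $f$ and $v$ extend holomorphically in $x_1$ to a strip. There $U$ is bounded, $|\nabla^jA|\le C_j\jx^{-1}$ for all $j\ge0$, and $f$, $v$ and their derivatives decay faster than any power.
\item[(c)] The solution of \eqref{lin} with $\cR=0$, $J=0$, $h=tf$ and initial value $v$ satisfies $\inf_{\RR\times[0,2]}b>0$.
\end{itemize}
\end{prop}

\subsubsection{Estimates for the linearized equation}

We use the theorem of Meyers \cite{Meyers} in the following form. If $G$ is symmetric, bounded and uniformly positive definite on $\HH$, there is $r_0>2$, depending only on the ellipticity constants, such that for $2\le r\le r_0$ and $J\in L^r$ the problem
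\begin{equation}\label{ell}
\dv(G\nabla\phi)=\dv J,\qquad\phi|_{\pa\HH}=0,
\end{equation}
has a unique solution with $\nabla\phi\in L^r$, and $\|\nabla\phi\|_{L^r}\le C\|J\|_{L^r}$. (On the half-plane this follows from a Neumann series, since the $L^r$ norm of $\nabla\Delta^{-1}\dv$ tends to one as $r\to2$.) Suppose also that $G\in C^m_b$. Differentiating in $x_1$, and then solving the equation for $\pa_2^2\phi$, we get
\begin{equation}\label{ellest}
\|\nabla\phi\|_{W^{m,r}}\le C\|J\|_{W^{m,r}}.
\end{equation}
For $r=2$ this also holds for complex coercive $G$, by the Lax-Milgram lemma.

\begin{lem}\label{lemlin}
Consider a profile such that $A$ is bounded with all its derivatives, and let $2\le r\le r_0$. Suppose that $v\in W^{m,r}$, and that $\cR,J\in W^{m,r}$ and $h\in W^{m+1,r}(\RR)$ are continuous in $t\in[0,2]$.
\begin{itemize}
\item[(i)] Problem \eqref{lin} has a unique solution with $V,\nabla Q\in C([0,2];W^{m,r})$. Its norm is at most a constant times the norm of the data, and the constant depends only on $m$, $r$ and $\|A\|_{C^m_b}$.
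\item[(ii)] Let $m=r=2$. Suppose that the matrices $A_n$ of a sequence of profiles are bounded in $C^2_b$ and converge to $A$ locally in $C^2$, and that the data converge in the above spaces. Then $\nabla Q_n\to\nabla Q$ uniformly on $\overline\HH\times[0,2]$.
\end{itemize}
\end{lem}

\begin{proof}
Apply \eqref{ellest} to $Q-e^{x_2}h$. This expresses $\nabla Q$ as a bounded linear function of $(V,J,h)$, continuous in $t$. The first equation of \eqref{lin} is then a linear ordinary differential equation in $W^{m,r}$, and (i) follows.

The limit solution $(V,Q)$ solves the $n$-th system if we add $(F_n^{-T}-F^{-T})\nabla Q$ to $\cR$ and $(G_n-G)\nabla Q+2(A_n-A)V$ to $J$. These terms tend to zero in $H^2$ by dominated convergence. The convergence is uniform in $t$, because $V$ and $\nabla Q$ range over compact subsets of $H^2$. Now (ii) follows from (i) and the Sobolev embedding.
\end{proof}

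\subsubsection{A growing gravity}

In the next two lemmas the profile is $(k_0,f_0)$. We first replace gravity by the function $\gamma(t)=e^{\Lambda(t-2)}\in(0,1]$.

\begin{lem}\label{lemgrow}
Let $(V^\gamma,Q^\gamma)$ solve \eqref{lin} with $h=\gamma tf_0$ and all the other data equal to zero. If $\Lambda$ is large, there is $c_1>0$ such that
$$
b^\gamma:=\pa_2(\gamma X^0_2-Q^\gamma)\big|_{\pa\HH}\ge c_1\quad\text{on }\RR\times[0,2].
$$
\end{lem}

\begin{proof}
Let $\tilde Q$ solve $\dv(G\nabla\tilde Q)=0$, with boundary value $tf_0$ and $\nabla\tilde Q\in L^2$. It is bounded, by the weak maximum principle, and $\nabla\tilde Q\in C([0,2];H^m)$ for all $m$. For every smooth function $\Phi$ we have
\begin{equation}\label{pull}
\dv\big(G\nabla(\Phi\circ X^0)\big)=(\Delta\Phi)\circ X^0 .
\end{equation}
Hence $X_2^0-\tilde Q=x_2+(tU^0_2-\tilde Q)$ solves the same elliptic equation as $\tilde Q$. The term in parentheses is bounded, it vanishes on $\pa\HH$, and its gradient tends to zero at infinity. Thus $\limsup_{|x|\to\infty}(X^0_2-\tilde Q)\le0$. The strong maximum principle and Hopf's lemma give $\pa_2(X^0_2-\tilde Q)>0$ on $\pa\HH$. This function is continuous in $(x_1,t)$ and tends to $1$ as $|x_1|\to\infty$, uniformly in $t$. So it is bounded below by some $c'>0$.

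By \eqref{ellest}, $\|\nabla(Q^\gamma-\gamma\tilde Q)\|_{H^2}\le C\|V^\gamma\|_{H^2}$, and therefore $\|V^\gamma_t\|_{H^2}\le C\gamma+C\|V^\gamma\|_{H^2}$. Gronwall's inequality yields
$$
\|V^\gamma(t)\|_{H^2}\le C\int_0^t\gamma\le C\frac{\gamma(t)}{\Lambda},
$$
with $C$ independent of $\Lambda$. We conclude that $b^\gamma\ge\gamma(t)(c'-C/\Lambda)$.
\end{proof}

\subsubsection{A distant source}

We fix $\Lambda$ as in Lemma \ref{lemgrow}. We now return to constant gravity, and reproduce the effect of $\gamma$ with a source in the equation for $Q$. Define $P_{-1}=0$, $P_0=\pa_2^2$ and
\begin{equation}\label{rec}
P_n=\Big(2+\frac2n\Big)\pa_1\pa_2P_{n-1}-\Big(1+\frac2n\Big)\pa_2^2\Delta P_{n-2},\qquad n\ge1.
\end{equation}
The operator $P_n$ is homogeneous of order $2n+2$. On harmonic functions it coincides with $2^n(n+1)(\pa_1\pa_2)^n\pa_2^2$. The reason for this definition will appear in Lemma \ref{lemkelvin}.

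\begin{lem}\label{lemsource}
There are $\varphi_0,\dots,\varphi_N\in C_c^\infty(\{x_1>3,\ x_2<0\})$ such that the solution of \eqref{lin} with
$$
\dv J=\sum_{n=0}^Nt^nP_n\varphi_n,\qquad h=tf_0,\qquad \cR=0,\qquad v=0
$$
satisfies $\inf_{\RR\times[0,2]}b>0$.
\end{lem}

\begin{proof}
For $S\in C_c^\infty(\HH)$, let $\cP$ be the decaying solution of $\Delta\cP=S$, $\cP|_{\pa\HH}=0$. Its derivatives of order at least one are $O(\jx^{-2})$, and
$$
\cT S(x_1):=\pa_2\cP(x_1,0)=\frac1\pi\int_\HH\frac{|y_2|\,S(y)}{(x_1-y_1)^2+y_2^2}\,dy.
$$
We claim that, for each $n$, the functions $\cT P_n\varphi$ with $\varphi\in C_c^\infty(\{x_1>0,\ x_2<0\})$ are dense in $C_0(\RR)$. Suppose that a finite measure annihilates all of them. Then its Poisson integral is annihilated by $(\pa_1\pa_2)^n\pa_2^2$ in the quadrant, hence in $\HH$ by analyticity. So the Fourier transform of the measure vanishes away from the origin, and by continuity the measure is zero. The claim follows from the Hahn-Banach theorem.

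Let $\sigma>0$. Approximating $1-\gamma$ by a polynomial and using the claim, we find a finite sum $S=\sum t^nP_n\tilde\varphi_n$, with the $\tilde\varphi_n$ supported in the quadrant, such that
\begin{equation}\label{target}
\big|\cT S(x_1,t)-(1-\gamma(t))e^{-x_1^2}\big|\le\sigma\quad\text{on }\RR\times[0,2].
\end{equation}
For large $D$, the function $S_D=D^{-1}S(x/D,t)$ has the form required in the statement. Moreover $S(X^0/D,t)=S(x/D,t)$, because $X^0-x$ is bounded and vanishes for $x_1\ge3$. Let $(V,Q)$ be the solution with source $S_D$. It has $V,\nabla Q\in H^m$ for every $m$. We compare it with
$$
Q^a=Q^\gamma+D\,\cP(X^0/D,t),\qquad V^a=V^\gamma-W,\qquad W=\int_0^t(\nabla\cP)(X^0(x,s)/D,s)\,ds.
$$
We have $V^a_t+F^{-T}\nabla Q^a=0$ and $V^a(0)=0$. Let $W_0(t)=\int_0^t\nabla\cP(0,s)\,ds$. Since $\dv U^0=0$, also $\dv(A^0W_0)=0$, and \eqref{pull} gives
$$
\dv(G\nabla Q^a+2A^0V^a)=S_D-2\dv\big(A^0(W-W_0)\big).
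$$
Here $|W-W_0|\le C_S\min(1,\jx/D)$, and the derivatives of $W$ are $O(1/D)$. By \eqref{decayA}, the field $A^0(W-W_0)$ and its derivatives are bounded by $C_S(D+|x|)^{-1}$. Its norm in $W^{2,r_0}$ is therefore at most $C_SD^{2/r_0-1}$. On $\pa\HH$, since $\cP(y)/y_2$ is smooth and $X_2^0=tf_0$,
$$
Q^a=tf_0\big(\gamma+\cT S(0,t)+O(1/D)\big),
$$
where the error is measured in $C^3([-1,1])$. By \eqref{target} and Lemma \ref{lemlin}(i) with $r=r_0$,
\begin{equation}\label{QQa}
|\nabla(Q-Q^a)|\le C\sigma+C_SD^{2/r_0-1},
\end{equation}
where $C$ does not depend on $S$.

It remains to compute, on $\pa\HH$,
$$
\pa_2(X_2^0-Q^a)=b^\gamma+\big[(1-\gamma)e_2-(\nabla\cP)(X^0/D,t)\big]\cdot\pa_2X^0 .
$$
If $|x_1|\le1$, the bracket has modulus at most $\sigma+C_S/D$. If $|x_1|\ge1$, then $\pa_2X^0=e_2$ and $X^0\in\pa\HH$, so the last term equals $1-\gamma-\cT S(X^0_1/D,t)\ge-\sigma$. Together with \eqref{QQa}, this gives $b\ge c_1-C\sigma-C_SD^{2/r_0-1}$. We choose first $\sigma$ small and then $D$ large.
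\end{proof}

\subsubsection{Removing the source}The next lemma shows that, inside a weak shear, the source $t^nP_n\varphi$ can be traded for an initial velocity. The solution it provides is a truncated Taylor series of the sheared waves of \cite{Kelvin,Orr}.

\begin{lem}\label{lemkelvin}
Let $\varphi\in C_c^\infty(\HH)$, $n\ge0$ and $\mu>0$. Suppose that $U-\mu x_1e_2$ is constant near the support of $\varphi$. Then there is a smooth pair $(V^c,Q^c)$, supported in the support of $\varphi$, such that $\dv V^c|_{t=0}=0$, $V^c_t+F^{-T}\nabla Q^c=0$ and
\begin{equation}\label{kelvin}
\dv(G\nabla Q^c+2AV^c)=-t^nP_n\varphi+\mu\,t^{n+1}\frac{n+3}{n+1}\,\pa_2^2P_{n-1}\varphi .
\end{equation}
\end{lem}

\begin{proof}
Put $s=\mu t$. Near the support of $\varphi$ we have $F^{-T}\nabla=(\pa_1-s\pa_2,\pa_2)$, and the left-hand side of \eqref{kelvin} is
$$
(\Delta-2s\pa_1\pa_2+s^2\pa_2^2)Q^c+2\mu\,\pa_2V^c_1 .
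$$
Let $Q_j=\Delta^{n-1-j}P_j\varphi$ for $0\le j\le n-1$, and $Q_j=0$ otherwise. We take
$$
Q^c=\mu^{-n}\sum_js^jQ_j,\qquad V^c=\tfrac12\mu^{-n-1}\nabla^\perp\Delta^n\varphi-\int_0^tF^{-T}\nabla Q^c\,dt'.
$$
Then $\mu^n$ times the left-hand side of \eqref{kelvin} is a polynomial in $s$. Its constant term is $\Delta Q_0-\Delta^nP_0\varphi$, and the coefficient of $s^j$, $j\ge1$, is
$$
\Delta Q_j-\Big(2+\frac2j\Big)\pa_1\pa_2Q_{j-1}+\Big(1+\frac2j\Big)\pa_2^2Q_{j-2}.
$$
By \eqref{rec}, the coefficients with $j<n$ vanish. The coefficient of $s^n$ is $-P_n\varphi$, that of $s^{n+1}$ is $\frac{n+3}{n+1}\pa_2^2P_{n-1}\varphi$, and the remaining ones are zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsign}]
Take the functions $\varphi_n$ of Lemma \ref{lemsource}. Choose $f_1\in C_c^\infty((3,\infty))$ such that $f_1'=1$ on an open interval containing the projections of their supports on the $x_1$ axis. The profile $(k_0,f_0+\mu f_1)$ has velocity $U^0+\mu f_1(x_1)e_2$. For this profile, solve \eqref{lin} with $\cR=0$, $v=0$, $h=t(f_0+\mu f_1)$ and
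$$
\dv J=\sum_n\Big(t^nP_n\varphi_n-\mu\,t^{n+1}\frac{n+3}{n+1}\,\pa_2^2P_{n-1}\varphi_n\Big).
$$
By Lemmas \ref{lemlin}(ii) and \ref{lemsource}, we have $\inf b>0$ if $\mu$ is small. We fix such a $\mu$ and add the pairs $(V^c,Q^c)$ given by Lemma \ref{lemkelvin}. This cancels the source and changes nothing near $\pa\HH$. We obtain (c), with a divergence free $v\in C_c^\infty(\HH)$.

We make the data analytic in two steps. First we replace $k_0$ by $k_0+\theta\al$, with $\theta>0$. On the support of $A$ the function $\al(x)$ is bounded, and it equals either $(x_1-2x_2)/(1-(1+\theta)x_2)$ or $x_1/(1-\theta x_2)$. So, as $\theta\to0$, the matrix $A$ stays bounded in every $C^m_b$ and converges locally. By Lemma \ref{lemlin}(ii) and \eqref{defb}, property (c) persists for a small $\theta$, which we fix.

Second, we convolve $k$, $f$ and $v$ with the heat kernel in the horizontal variable. This preserves $\dv v=0$ and $k'\ge\theta$. Since
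$$
\nabla\al=\frac{(1,k(\al))}{1+|x_2|k'(\al)},
$$
every derivative of $\al$ is bounded by a power of $1+|\al|$ times $C/(1+|x_2|)$. Moreover $\jx\le C(1+|\al|)(1+|x_2|)$, and $f$ decays exponentially with all its derivatives. Hence $|\nabla^jA|\le C_j\jx^{-1}$, uniformly for small times of the heat kernel. By Lemma \ref{lemlin}(ii) again, (c) persists if that time is small. Property (a) holds if the three small parameters are small enough.

The resulting $k$, $f$ and $v$ are entire in the horizontal variable, and $\mathrm{Re}\,k'\ge\theta/2$ on some strip. On this strip the map $\al\mapsto\al+|x_2|k(\al)$ has derivative with real part at least $1+\theta|x_2|/2$. So it is injective, and its image contains the strip. Thus $\al(x)$ extends holomorphically in $x_1$ with the same bounds, and (b) follows.
\end{proof}

\subsection{Existence near an approximate solution}\label{subexist}

In this subsection $\gv$ is any constant vector. An \emph{approximate solution} on $[0,2]$ is a pair $(\bar X,\bar q)$ such that $\bar F=\nabla\bar X\in C^2_t\cC$, $\bar X_t\in C^1_t\cH$, $\bar q|_{\pa\HH}=0$, and $\pa_t\det\bar F=0$ at $t=0$. Its \emph{errors} are fields $\cR_0$, $J_0$ such that
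$$
\cR_0=\gv-\bar X_{tt}-\bar F^{-T}\nabla\bar q,\qquad \dv J_0=\pa_t^2\det\bar F .
$$

\begin{prop}\label{propexist}
Given $M,\rho_0>0$, there are $\ep_0,C>0$ with the following property. Suppose that an approximate solution satisfies, for $0\le t\le2$,
\begin{gather*}
\|\bar F\|_{C^3_{\rho_0}}+\|\bar F_t\|_{C^3_{\rho_0}}\le M,\qquad \det\bar F\ge1/M,\\
\|\bar F_{tt}\|_{C^3_{\rho_0}}+\|\nabla\bar q\|_{C^3_{\rho_0}}\le\ep_0,\qquad
\|\cR_0\|_{H^3_{\rho_0}}+\|J_0\|_{H^3_{\rho_0}}\le\cE,
\end{gather*}
where $0<\cE\le\ep_0$ and all these functions are continuous in time in these norms. Then \eqref{lag} has a solution $X=\bar X+Y$, $q=\bar q+\phi$ on $[0,2]$, with $Y=Y_t=0$ at $t=0$, $F\in C^2_t\cC$, $X_t\in C^1_t\cH$ and
\begin{equation}\label{close}
|\nabla\phi|+|\nabla Y|+|\nabla Y_t|+|\pa_1^2Y|\le C\cE .
\end{equation}
\end{prop}

We will use the abstract Cauchy-Kowalevski theorem of Nishida \cite{Nishida}. After rescaling the unknown and the time, it reads as follows. Let $B_\rho$, $0<\rho\le\rho_1$, be Banach spaces with $B_\rho\subset B_{\rho'}$ and $\|\cdot\|_{\rho'}\le\|\cdot\|_\rho$ for $\rho'<\rho$. There is $\vartheta>0$, depending only on $\rho_1$, with this property. Suppose that for all $\rho'<\rho$ the map $\Psi:[0,2]\times\{\|y\|_\rho<R\}\to B_{\rho'}$ is continuous, and that
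\begin{equation}\label{nishida}
\|\Psi(t,y)-\Psi(t,\tilde y)\|_{\rho'}\le\frac{\vartheta}{\rho-\rho'}\|y-\tilde y\|_\rho,\qquad\|\Psi(t,0)\|_{\rho_1}\le\vartheta R.
\end{equation}
Then $y_t=\Psi(t,y)$, $y(0)=0$ has a solution in $C^1([0,2];B_{\rho_1/2})$ with $\|y(t)\|_{\rho_1/2}<R$.

\begin{proof}[Proof of Proposition \ref{propexist}]
Let $V=Y_t$, $W=Y_{tt}$ and $F=\bar F+\nabla Y$. In view of the initial conditions, $\pa_t\det F=0$ is equivalent to $\pa_t^2\det F=0$. By \eqref{piola}, system \eqref{lag} becomes
\begin{equation}\label{proj}
W=\cR-F^{-T}\nabla\phi,\qquad \dv(F^\sharp W+J)=0,\qquad\phi|_{\pa\HH}=0,
\end{equation}
where
$$
\cR=\cR_0+(\bar F^{-T}-F^{-T})\nabla\bar q,\qquad J=J_0+\bar F_{tt}^\sharp Y+2\bar F_t^\sharp V+(\nabla V)^\sharp V .
$$
For given $F,\cR,J$, system \eqref{proj} is problem \eqref{ell} with the matrix $F^\sharp F^{-T}$. We write its solution as $W=\Pi(F)(\cR,J)$.

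Choose $\rho_1\le\min(\rho_0,1)$, depending only on $M$ and $\rho_0$, so that for $|\mathrm{Im}\,x_1|<\rho_1$ the matrix $\bar F^\sharp\bar F^{-T}$ is uniformly coercive, and $\det\bar F$ and $\pa_1\bar X\cdot\pa_1\bar X$ stay away from zero. The solution operator commutes with horizontal translations and depends holomorphically on the coefficients. So by \eqref{ellest}, $\Pi(\bar F)$ is bounded on $H^2_\rho$ and on $H^3_\rho$, uniformly for $\rho\le\rho_1$. Since $H^2_\rho$ is an algebra, a Neumann series shows that $\Pi(F)$ is bounded on $H^2_\rho$, and Lipschitz as a function of $\nabla Y$, when $\|\nabla Y\|_{H^2_\rho}$ is small.

We split $W=\cL V+\cN(Y,V)$, where
$$
\cL V=\Pi(\bar F)(0,2\bar F_t^\sharp V).
$$
The operator $\cL$ is bounded on $H^3_\rho$. We claim that $\cN$ loses only one horizontal derivative, with a small constant. Let $(Y,V)$ range over the ball of small radius $R$ in $B_\rho=H^3_\rho\times H^3_\rho$, and put $\kappa=\ep_0+R$. Every term of $\cN$ is at least quadratic in $(Y,V)$, or contains one of the factors $\cR_0,J_0,\nabla\bar q,\bar F_{tt}$. So, as a map into $H^2_\rho$, $\cN$ has size and Lipschitz constant at most $C\kappa$. The same holds for $\pa_1\cN$ in $H^2_{\rho'}$, with the constant $C\kappa/(\rho-\rho')$.

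To estimate $\pa_2\cN$, write $[B,B']=Be_2\cdot B'e_1-Be_1\cdot B'e_2$, so that $\curl(F^TW)=[F,\nabla W]$. The fields $F^T(W+\bar X_{tt})$, $\bar F^T(\cR_0+\bar X_{tt})$ and $\bar F^T\cL V$ are gradients. Using this and the divergence condition in \eqref{proj}, we get
\begin{align*}
[F,\nabla\cN]&=[\bar F,\nabla\cR_0]-[\nabla Y,\bar F_{tt}+\nabla\cL V],\\
\tr(F^\sharp\nabla\cN)&=-\dv J_0-\tr\big((\nabla Y)^\sharp(\bar F_{tt}+\nabla\cL V)\big)-2\det\nabla V .
\end{align*}
The right-hand sides have size and Lipschitz constant at most $C\kappa$ in $H^2_\rho$. The left-hand sides are
$$
\pa_2X\cdot\pa_1\cN-\pa_1X\cdot\pa_2\cN\qquad\text{and}\qquad(\pa_1X)^\perp\cdot\pa_2\cN-(\pa_2X)^\perp\cdot\pa_1\cN .
$$
Since $\pa_1X\cdot\pa_1X$ stays away from zero, we can solve for $\pa_2\cN$. Hence $\cN$ is Lipschitz from the ball of $B_\rho$ into $H^3_{\rho'}$, with constant $C\kappa/(\rho-\rho')$, as claimed. Also, $\cN(0,0)=\Pi(\bar F)(\cR_0,J_0)$ has norm at most $C\cE$ in $H^3_{\rho_1}$.

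Let $\mathcal S(t)$ be the propagator of the linear system $(Y,V)_t=(V,\cL V)$. Both $\mathcal S$ and $\mathcal S^{-1}$ are bounded on every $B_\rho$, uniformly on $[0,2]$. The unknown $y=\mathcal S^{-1}(Y,V)$ must solve $y_t=\mathcal S^{-1}(0,\cN(\mathcal Sy))$. We take $R=C'\cE$, with $C'$ so large that the second condition in \eqref{nishida} holds. The first one then holds if $\ep_0$ is small. We obtain a solution $Y\in C^2([0,2];H^3_{\rho_1/2})$, with $Y$ and $Y_t$ of size $O(\cE)$ in $H^3_{\rho_1/2}$. By \eqref{proj}, $\nabla\phi=O(\cE)$ in $H^2$, and \eqref{close} follows.

It remains to prove the higher regularity. As $F^TX_{tt}$ is a gradient, the Cauchy invariant $\omega=[F,F_t]$ does not depend on $t$. In particular $\omega\in\cH$. Together with $\pa_t\det F=0$, this gives
\begin{equation}\label{cauchy}
\pa_t\pa_2X=\frac{(\pa_1X_t\cdot\pa_2X-\omega)\,\pa_1X-\big((\pa_1X_t)^\perp\cdot\pa_2X\big)(\pa_1X)^\perp}{\pa_1X\cdot\pa_1X}.
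\end{equation}
We know that $F\in C^2_tC^0_\rho$. If $F\in C^2_tC^m_\rho$, then $\pa_1X\in C^2_tC^{m+1}_{\rho'}$ for every $\rho'<\rho$, because $\nabla\pa_1X=\pa_1F$. Equation \eqref{cauchy} is a linear ordinary differential equation for $\pa_2X$, so $\pa_2X$ belongs to the same space. By induction, $F\in C^2_t\cC$. Likewise, if $X_t\in C^1_tH^m_\rho$, then $\pa_1X_t$ and, by \eqref{cauchy}, $\pa_2X_t$ belong to $C^1_tH^m_{\rho'}$. Thus $X_t\in C^1_t\cH$.
\end{proof}

\subsection{The nonlinear case}\label{subend}

\begin{proof}[Proof of Theorem \ref{thmgen}]
We divide the proof into four steps.

\emph{Step 1: the unperturbed solution.} Let $v_0=u_0\circ X_0$ and let $\tau_0>0$ be small. For the gravity $\tau_0^2\gv$, consider the approximate solution
$$
\bar X=X_0+\tau_0t\,v_0,\qquad \bar q=-\tau_0^2g\,\big(\bar X_2-e^{x_2}\bar X_2(x_1,0,t)\big).
$$
Its errors are $\cR_0=-\tau_0^2g\,\bar F^{-T}\nabla(e^{x_2}\bar X_2(x_1,0,t))$ and $J_0=\tau_0^2(\nabla v_0)^\sharp v_0$, so Proposition \ref{propexist} applies. Undoing the rescaling of time, we get a solution $(X^*,q^*)$ with datum $(\Omega_0,u_0)$ on a short interval. It satisfies $F^*\in C^2_t\cC$, $X^*_t\in C^1_t\cH$ and, by \eqref{lag}, $\nabla q^*\in C^0_t\cC$.

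We translate the labels so that $y_0=X_0(0)$. Write $\nabla X_0(0)=OB$, where $O$ is a rotation and $B$ is upper triangular with positive diagonal. The map $B$ preserves $\HH$ and the horizontal direction. Replacing $X^*$, $q^*$, $\gv$ by $O^{-1}X^*(B^{-1}x,t)$, $q^*(B^{-1}x,t)$, $O^{-1}\gv$, we may assume that $F^*(0,0)=I$. Then $\nabla q^*(0,0)=-a_0e_2$ with $a_0>0$. After shortening the time interval, there is $c_0\in(0,1)$ such that
\begin{equation}\label{back}
-\pa_2q^*|_{\pa\HH}\ge c_0a_0,\qquad |z^*(\al,t)-z^*(\beta,t)|\ge c_0|\al-\beta| .
\end{equation}

Since $\pa_1U^0(\cdot,0)$ has compact support, there is $K\geq1$ such that
\begin{equation}\label{far}
2\,|U^0(\al,0)-U^0(\beta,0)|\le\tfrac12c_0|\al-\beta|\qquad\text{if }(\al,\beta)\notin[-K,K]^2 .
\end{equation}
Let $\eta\le c_0/10$ be as in Lemma \ref{lemsplash}. We apply Proposition \ref{propsign} with $\eta/10$, and fix the resulting $U$, $A$, $f$, $v$, $V$, $Q$ and $b$. For small $\rho$, the matrix $G$ is coercive on $|\mathrm{Im}\,x_1|<\rho$, and the proof of Lemma \ref{lemlin}(i) works in $H^m_\rho$ for every $m$. Thus $V\in C^1_t\cH$ and $\nabla Q\in C^0_t\cH$. We fix $\rho_0\le1/2$ smaller than all the radii which have appeared. From now on, constants do not depend on the small parameters $\delta$ and $\ell$ unless indicated.

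\emph{Step 2: an approximate solution in the half-plane.} We first give $U$ finite energy. Write $U=\nabla^\perp\psi$ with $\psi(0)=0$, so that $|\psi|\le C\jx$. For $0<\nu<1$ let
$$
\chi=\exp\big(-\nu^2\log^2(1+x_1^2+x_2^2)\big),\qquad U^\nu=\nabla^\perp(\chi\psi),\qquad A^\nu=\nabla U^\nu,\qquad f^\nu=U^\nu_2(\cdot,0).
$$
All the following bounds hold for $|\mathrm{Im}\,x_1|\le\rho_0$. The function $\chi$ decays faster than any power, and
$$
|\chi|\le C,\qquad |1-\chi|\le C\nu\log(2+|x|),\qquad|\nabla^j\chi|\le C_j\nu\jx^{-j-\nu}\quad(j\ge1).
$$
Hence $A^\nu=\chi A+E$, where $E$ and its derivatives are $O(\nu\jx^{-1-\nu})$. Since $\det A=0$, the function $\det A^\nu$ and its derivatives are $O(\nu\jx^{-2-\nu})$. So $\det A^\nu=\dv J^\nu$, where the field $J^\nu=e_2\int_{-\infty}^{x_2}\det A^\nu$ and its derivatives are $O(\nu\jx^{-1-\nu})$. Also $f^\nu-f=(\chi-1)f+\psi\,\pa_1\chi$ on $\pa\HH$, where $\psi=\int_0^{x_1}f$ is bounded. Therefore, for every $m$,
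\begin{equation}\label{cut}
\|J^\nu\|_{H^m_{\rho_0}}\le C_m\sqrt\nu,\qquad \|A^\nu-A\|_{C^m_{\rho_0}}+\|f^\nu-f\|_{H^m_{\rho_0}}\le C_m\nu .
\end{equation}

Now take $\nu=\delta^4$ and $Y=\int_0^tV$, and define
$$
Z=tU^\nu+\delta Y,\qquad \varpi=\delta\big(Q-tU^\nu_2+te^{x_2}(f^\nu-f)\big).
$$
Then $Z\in C^2_t\cH$, $\nabla\varpi\in C^0_t\cH$ and $\varpi|_{\pa\HH}=0$. At $t=0$ we have $Z=0$ and $\dv Z_t=0$. In every $C^m_{\rho_0}$,
\begin{equation}\label{sizes}
\nabla Z=tA+O(\delta),\qquad\nabla Z_t=A+O(\delta),\qquad\nabla Z_{tt}=O(\delta),\qquad\nabla\varpi=O(\delta),
\end{equation}
and on $\pa\HH$,
\begin{equation}\label{rtflat}
-\pa_2\varpi=\delta(b-1)+O(\delta^2).
\end{equation}

Consider $\bar X=x+Z$, $\bar q=-\delta x_2+\varpi$ as an approximate solution for the gravity $-\delta e_2$. Using $\bar F^{-T}\nabla\bar X_2=e_2$ and \eqref{lin}, we find
$$
\cR_0=\delta\big((I+tA)^{-T}-\bar F^{-T}\big)\nabla Q-\delta\bar F^{-T}\nabla\big(\delta Y_2+te^{x_2}(f^\nu-f)\big).
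$$
By \eqref{lin} and $\dv v=0$ we have $\dv((I-tA)Y)=0$. So \eqref{piola} gives
$$
\det\bar F=1+\dv\Big(t^2J^\nu+\delta t(A-A^\nu)Y+\tfrac12\delta^2(\nabla Y)^\sharp Y\Big).
$$
By \eqref{cut} and \eqref{sizes}, both errors $\cR_0$ and $J_0$ are $O(\delta^2)$ in $H^3_{\rho_0}$.

\emph{Step 3: insertion in the unperturbed solution.} For small $\ell$ let $\tau=(\delta\ell/a_0)^{1/2}$. The pair
$$
X^\ell(x,t)=\ell^{-1}X^*(\ell x,\tau t),\qquad q^\ell(x,t)=(\tau/\ell)^2q^*(\ell x,\tau t)
$$
solves \eqref{lag} on $[0,2]$ with gravity $\delta\gv/a_0$. The functions $F^\ell$, $(F^\ell)^{-1}$ and $\delta^{-1}\nabla q^\ell$ are uniformly bounded in each $C^m_{\rho_0}$. As $\ell\to0$, we have $F^\ell\to I$ and $\delta^{-1}\nabla q^\ell\to-e_2$ locally uniformly. Their space derivatives, as well as $F^\ell_t$ and $F^\ell_{tt}$, tend to zero in each $C^m_{\rho_0}$. We define
$$
\bar X^\ell=X^\ell+Z^\ell,\qquad Z^\ell=\frac{F^\ell Z}{\det F^\ell},\qquad \bar q^\ell=q^\ell+\varpi .
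$$
Fix $\delta$ and let $\ell\to0$. By dominated convergence, as in Lemma \ref{lemlin}(ii), $Z^\ell\to Z$ in $C^2([0,2];H^m_{\rho_0})$ for every $m$.

Recall that $A\to0$ at infinity. By \eqref{sizes}, the matrix $\bar F^\ell$ is close to $F^\ell$ outside a large fixed ball, and close to $I+tA$ inside it. So there is $M$, independent of $\delta$, for which the first two hypotheses of Proposition \ref{propexist} hold when $\delta$ is small and $\ell\le\ell_0(\delta)$. For such $\ell$, the terms $\bar F^\ell_{tt}$ and $\nabla\bar q^\ell$ are $O(\delta)$.

By \eqref{piola},
$$
\det\bar F^\ell=\det F^\ell+\dv\Big(Z+\tfrac12(\nabla Z^\ell)^\sharp Z^\ell\Big).
$$
In particular $\pa_t\det\bar F^\ell=0$ at $t=0$. The errors of $(\bar X^\ell,\bar q^\ell)$ are
\begin{align*}
\cR_0^\ell&=\big((F^\ell)^{-T}-(\bar F^\ell)^{-T}\big)\nabla q^\ell-Z^\ell_{tt}-(\bar F^\ell)^{-T}\nabla\varpi,\\
J_0^\ell&=J_0+\tfrac12\pa_t^2\big((\nabla Z^\ell)^\sharp Z^\ell-(\nabla Z)^\sharp Z\big).
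\end{align*}
Each term of $\cR_0^\ell$ is the product of $\nabla Z^\ell$, $Z^\ell_{tt}$ or $\nabla\varpi$ with bounded, locally convergent coefficients. Hence $\cR_0^\ell\to\cR_0$ and $J_0^\ell\to J_0$ in $H^3_{\rho_0}$, uniformly in $t$. So we can take $\cE=C\delta^2$ for $\ell\le\ell_0(\delta)$. If $\delta$ is small, Proposition \ref{propexist} gives an exact solution $(X,q)$ on $[0,2]$.

\emph{Step 4: the sign conditions.} By \eqref{close} and \eqref{rtflat},
$$
-\delta^{-1}\pa_2q=-\delta^{-1}\pa_2q^\ell+b-1+O(\delta)\quad\text{on }\pa\HH .
$$
The first term on the right is at least $c_0$ everywhere, and it tends to $1$ on bounded sets. The function $b$ has a positive lower bound, and it tends to $1$ as $|x_1|\to\infty$, uniformly in $t$. Taking first $\delta$ and then $\ell$ small, we obtain
$$
-\pa_2q\ge\tfrac\delta4\min(c_0,\inf b)>0\quad\text{on }\pa\HH\times[0,2].
$$

By \eqref{close}, \eqref{sizes} and Proposition \ref{propsign}(a), we can also ensure that
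\begin{equation}\label{curve}
\big\|\pa_\al\big(z-z^\ell-tU^0(\al,0)\big)\big\|_{C^1_b(\RR\times[0,2])}\le\tfrac34\eta .
\end{equation}
Together with \eqref{back} and \eqref{far}, this excludes self-intersections with $(\al,\beta)\notin[-K,K]^2$. Since $\pa_\al z^\ell\to e_1$ in $C^1([-K,K]\times[0,2])$, Lemma \ref{lemsplash} applies for small $\ell$. So there is $T\in(0,2)$ such that the interface is injective for $t<T$ and identifies exactly one pair of points at $t=T$.

We return to the original variables. There $X-x$ is bounded, so $X$ is injective before the contact, as observed in Section \ref{seceq}. The solution thus splashes in the stable regime at time $\tau T$, at a point within distance $C_\delta\sqrt\ell$ of $y_0$. Its initial domain is $\Omega_0$. Its initial velocity is $u_0+w$, where $w$ is divergence free and is given, in the normalized labels, by
$$
\frac\ell\tau\,\frac{F^*(x,0)}{\det F^*(x,0)}\,(U^\nu+\delta v)\Big(\frac x\ell\Big).
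$$
As $\ell/\tau=(a_0\ell/\delta)^{1/2}$, we get $\|w\|_{C^\lambda}+\|w\|_{H^{1+\lambda}}\le C_\delta\,\ell^{1/2-\lambda}$. Taking $\ell$ small concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmflat}]
We apply the previous construction to the state of rest $X^*=x$, $q^*=-gx_2$. The field $U^\nu+\delta v$ is a Schwartz field, so only (a) has to be proved. In the rescaled variables $z^\ell=(\al,0)$, and \eqref{curve} gives
$$
|\pa_\al z_1-1-t\,\pa_1U^0_1(\al,0)|\le\eta,\qquad|\pa_t\pa_\al z_1-\pa_1U^0_1(\al,0)|\le\eta
$$
on $\RR\times[0,2]$, with $\eta\le1/10$. At any point where $\pa_\al z_1\le1/2$, the first inequality gives $\pa_1U_1^0(\al,0)\le-1/5$, and then the second one gives
$$
\pa_t\pa_\al z_1\le-\tfrac1{10}.
$$
This is the turning criterion of \cite{ccfgl,GG}. It shows that $\inf_\al\pa_\al z_1(\al,t)$ is strictly decreasing once it is below $1/2$. This infimum is continuous in $t$, it equals $1$ at $t=0$, and it is negative at $t=T$ by Lemma \ref{lemsplash}. Hence it changes sign exactly once.
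\end{proof}

\begin{proof}[Proof of Corollary \ref{cordense}]
Let $X_0=(x_1,x_2+\zeta(x_1))$. The field $v_0=(\nabla X_0)^{-1}\,u\circ X_0$ is divergence free on $\HH$. We convolve $\zeta$ and $v_0$ with the heat kernel in $x_1$, and define a new domain and a new velocity by the same two formulas. As the time of the heat kernel tends to zero, $\zeta$ and $u\circ X_0$ converge in every $H^j$. By \eqref{ellest}, applied to the equation for $q+g(X_{0,2}-e^{x_2}\zeta)$, the function $RT$ converges uniformly. So the approximations are analytic stable data, and we apply Theorem \ref{thmgen} to them.
\end{proof}

\end{document}
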